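\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\title[Localization for piecewise analytic potentials]{Nonperturbative localization for piecewise analytic potentials over rotations and interval exchanges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that positivity of the Lyapunov exponent implies Anderson localization, for almost every frequency and phase, for all one-frequency quasiperiodic Schr\"odinger operators with piecewise analytic potentials. Jumps, corners and flat pieces are allowed, no monotonicity or largeness is assumed, and no energies are excluded. The same holds over almost every interval exchange transformation. We also show that the localization half of the sharp arithmetic transition fails in the class of potentials of bounded variation. The main tool is a large deviation estimate for discontinuous cocycles.
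\end{abstract}
\maketitle

\section{Introduction and the main results}

A positive Lyapunov exponent $L(E)$ is expected to produce Anderson localization, that is, pure point spectrum with exponentially decaying eigenfunctions, unless the potential almost repeats itself. For the quasiperiodic operators on $\ell^2(\Z)$
\begin{equation}\label{eq_rot}
(H(x)\psi)(n)=\psi(n+1)+\psi(n-1)+f(x+n\alpha)\psi(n),
\end{equation}
with $1$-periodic $f$, repetitions are measured by $\beta(\alpha)=\limsup q_k^{-1}\log q_{k+1}$, where $p_k/q_k$ are the convergents of $\alpha$. Jitomirskaya and Kachkovskiy \cite{JK3} proved that, for every $f$ of bounded variation and almost every $x$, there are no eigenvalues with $0<L(E)<\beta(\alpha)$. Thus discontinuities of $f$ do not affect this half of the arithmetic transition.

The other half, localization for $L(E)>\beta(\alpha)$, is far less understood. This is so even for almost every $\alpha$, when $\beta(\alpha)=0$ and the question is whether $L(E)>0$ implies localization. The nonperturbative answers rely on one of two structures.

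The first is analyticity on the whole circle. After the work \cite{J} on the almost Mathieu operator, Bourgain and Goldstein \cite{BG} gave a positive answer for all analytic $f$ and almost every $\alpha$, and Klein \cite{Kl} extended it to a range of Gevrey classes. For results at fixed frequency, see \cite{AYZ,GJ} and, at large coupling, \cite{CSZ,LWYZ}. For H\"older continuous $f$ there is a result of Chan, Goldstein and Schlag \cite{CGS}, but it discards a null set of energies, which may carry the spectral measure.

The second is monotonicity \cite{JK1,JK2}. Jitomirskaya, Levi and Stoiber \cite{JLS} recently obtained the sharp transition for nonconstant monotone $C^1$ functions on $[0,1)$, and for perturbations small enough to keep the finite volume eigenvalues monotone in $x$. They expect such non-monotone discontinuous potentials to be localized also at large coupling, or even at all couplings, and point out that no applicable result seems to exist.

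In this paper we treat a class with neither structure. We call $f\colon[0,1)\to\R$ {\it piecewise analytic} if there are points $0=b_0<\dots<b_J=1$ such that, on each $[b_{i-1},b_i)$, $f$ coincides with a function holomorphic in a neighborhood of $[b_{i-1},b_i]$. Examples are all piecewise polynomial functions, $|\cos\pi x|$, and $\cos 2\pi x+\ep x$.

Once $f$ may be discontinuous, the dynamics may be discontinuous as well. Let $d\ge2$ and let $\pi$ be an irreducible permutation of $\{1,\dots,d\}$, meaning that it preserves no set $\{1,\dots,j\}$ with $j<d$. For $\xi$ in the simplex $\{\xi\in\R^d\colon \xi_j>0,\ \sum\xi_j=1\}$, the {\it interval exchange} $T=T_\xi$ of $[0,1)$ is defined by
\begin{equation}\label{eq_iet}
Ty=y-\zeta_j+\zeta_j'\quad\text{on }[\zeta_j,\zeta_j+\xi_j),\qquad
\zeta_j=\sum_{i<j}\xi_i,\quad \zeta'_j=\sum_{\pi(i)<\pi(j)}\xi_i .
\end{equation}
We consider the operators
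\begin{equation}\label{eq_h}
(H(x)\psi)(n)=\psi(n+1)+\psi(n-1)+f(T^nx)\psi(n).
\end{equation}
For $d=2$ these are exactly the operators \eqref{eq_rot}, with $\alpha=\xi_2$. Put
$$
S(y)=\begin{pmatrix}E-f(y)&-1\\1&0\end{pmatrix},\qquad M_n(y)=S(T^{n-1}y)\cdots S(y),
$$
$$
u_n(y)=\frac1n\log\|M_n(y)\|,\qquad L_n(E)=\int_0^1u_n(y)\,dy,\qquad L(E)=\lim_{n\to\infty} L_n(E)=\inf_n L_n(E).
$$
Our main result is

\begin{theorem}\label{main}
Let $f$ be piecewise analytic and $x\in(0,1)$. Then the following holds for almost every $\xi$. If $L(E)>0$ and $\psi\ne0$ is a polynomially bounded solution of $H(x)\psi=E\psi$, then
\begin{equation}\label{eq_decay}
\lim_{|k|\to\infty}\frac{\log\left(|\psi(k)|^2+|\psi(k-1)|^2\right)}{2|k|}=-L(E).
\end{equation}
Consequently, for almost every $(\xi,x)$, the operator $H(x)$ has Anderson localization in $\{E\colon L(E)>0\}$. In particular, this is true for \eqref{eq_rot} and almost every $(\alpha,x)$.
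\end{theorem}

The same method gives information on the set where $L$ is positive.

\begin{theorem}\label{th_le}
Let $f$ be piecewise analytic. For almost every $\xi$, the function $L$ is continuous on $\R$. If $f$ is not constant on any interval, then, for almost every $\xi$, the Lyapunov exponent of the potential $\lambda f$ satisfies $L(E)/\log|\lambda|\to1$ as $|\lambda|\to\infty$, uniformly on the spectrum.
\end{theorem}

We obtain two corollaries without assumptions on $L$. The first one is immediate.

\begin{cor}\label{cor_large}
Let $f$ be piecewise analytic and not constant on any interval. There is an almost everywhere finite function $\lambda_0(\xi)$ such that, for every $\lambda$, the operator with potential $\lambda f$ has Anderson localization for almost every $(\xi,x)$ with $\lambda_0(\xi)<|\lambda|$.
\end{cor}

\begin{cor}\label{cor_all}
Let $f$ be piecewise analytic and $\int_0^1f'(y)\,dy\ne0$, where $f'$ is the pointwise derivative. Then, for almost every $(\xi,x)$, the operator $H(x)$ has eigenvalues, and it has Anderson localization outside the closed set $\{L=0\}$, which has Lebesgue measure zero. If $f$ is strictly increasing on each $[b_{i-1},b_i)$, then, for almost every $(\xi,x)$, it has Anderson localization on the whole spectrum.
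\end{cor}

Corollary \ref{cor_all} applies at arbitrarily small coupling. Its first hypothesis only says that the jumps of the periodic extension of $f$ do not add up to zero. Operators over interval exchanges were studied by Chaika, Damanik and Kr\"uger \cite{CDK}, who obtained results on the absence of absolutely continuous and of point spectrum. We are not aware of earlier localization results for typical interval exchanges other than rotations. Corollary \ref{cor_large} applies, for instance, to $\lambda\cos(2\pi T^nx)$, and Corollary \ref{cor_all} applies to $\lambda T^nx$ for every $\lambda>0$.

In view of \cite{JK3}, one may ask whether $L(E)>\beta(\alpha)$ implies localization for all $f$ of bounded variation. It does not, even for frequencies of bounded type. Denote by $\cN$ the density of states measure, and call $\alpha$ Diophantine if $q_{k+1}\le Cq_k^C$ for some $C$.

\begin{theorem}\label{th_counter}
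Let $\alpha$ be Diophantine, with infinitely many partial quotients $a_k\ge4$, and let $\eta>0$. There exists $f$ of bounded variation such that $\cN\{E\colon L(E)>1\}>1-\eta$, while the operator \eqref{eq_rot} has no eigenvalues for almost every $x$.
\end{theorem}

Almost every $\alpha$ satisfies these assumptions. Two questions remain open. The full measure set in Theorem \ref{main} is not described arithmetically, so we do not obtain the sharp transition for piecewise analytic $f$ when $\beta(\alpha)>0$. We also do not know whether Theorem \ref{main} holds for every fixed $f$ of bounded variation.

The proof in \cite{BG} starts from the subharmonic extension of $u_n$ to a strip, which a single jump or corner destroys. In our setting $M_n$ is analytic only on intervals of length about $1/n$. However, its formula on any one of these intervals extends to a complex disc of radius independent of $n$, and obeys almost the same upper bound there, although it no longer describes the original operator. A counting argument, used by Damanik and Lenz \cite{DL} for locally constant cocycles, shows that each interval contains one point where $u_n$ is nearly maximal. Since the disc is about $n$ times larger than the interval, this single point yields a large deviation estimate with an arbitrary power of $n$. This is done in Section \ref{sec_ldt}. In Section \ref{sec_loc} we follow the scheme of \cite{BG}, with an elimination of resonances that does not require $T^kx$ to be continuous in the parameters.

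\section{Some preliminaries: cells and good scales}

Throughout, $|\cdot|$ denotes the Lebesgue measure of a set, and $H_{[a,b]}$ is the restriction of $H$ to $[a,b]\cap\Z$. In the proof of Theorem \ref{main}, we include the phase $x$ among the points $b_i$.

\subsection{Lines of interval exchanges}
Let $\tau_j=\pi(j)-j$. The simplex is foliated by the segments
\begin{equation}\label{eq_line}
\xi(\alpha)=\xi^0+\alpha\tau .
\end{equation}
By Fubini's theorem, it suffices to prove our statements for almost every $\alpha$ on each segment.\footnote{The exceptional sets are Borel sets or their projections, and are therefore Lebesgue measurable.} For $d=2$, the parameter $\alpha$ is the frequency up to a sign and a shift. Denote the derivative in $\alpha$ by a dot. Irreducibility of $\pi$ gives
\begin{equation}\label{eq_slopes}
\dot\zeta_j\ge1\ \text{ unless }\zeta_j=0,\qquad \dot\zeta'_j\le-1\ \text{ unless }\zeta_j'=0,\qquad \dot\zeta_j'-\dot\zeta_j\le-1\ \text{ for all }j.
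\end{equation}
Hence, as long as the orbit of a fixed point $y$ between the times $0$ and $k$ visits the exchanged intervals in the same order, $T^ky$ is an affine function of $\alpha$, and
\begin{equation}\label{eq_steep}
|k|\le|\partial_\alpha T^ky|\le C|k|.
\end{equation}

\subsection{Cells}
Let $\cB=\{\zeta_1,\dots,\zeta_d\}\cup\{b_0,\dots,b_{J-1}\}$. The points $T^sb$, with $b\in\cB$ and $|s|\le n$, divide $[0,1)$ into at most $Cn$ intervals, closed on the left and open on the right. We call them {\it $n$-cells}, and denote the length of the shortest one by $\ell_n$. If $I$ is an $n$-cell and $|s|\le n$, then $T^s$ is a translation on $I$, and the interior of $T^sI$ contains no point of $\cB$.

\begin{prop}\label{prop_typical}
Almost every $\xi$ has the following properties.
\begin{enumerate}
\item[(a)] The Birkhoff averages of every piecewise continuous function converge uniformly to its integral.
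\item[(b)] The points $\zeta_2,\dots,\zeta_d$ differ from all $b_i$. If $T^sb=b'$ with $s\ge1$ and $b,b'\in\cB$, then $s=1$ and $b'=0$.
\item[(c)] There is $c\in(0,1)$ such that, for every large $n$, the interval $[n,n^4]$ contains an even integer $m$ with $\ell_{2m}\ge c/m$.
\end{enumerate}
\end{prop}

We call such $\xi$ {\it typical}, and we call the even integers $m$ with $\ell_{2m}\ge c/m$ {\it good scales}. Property (c) is a quantitative form of Boshernitzan's condition. We deduce it from the following result of Athreya \cite{Ath}, which also follows from \cite[Theorem 1.1]{CE}. Let $g_t=\operatorname{diag}(e^t,e^{-t})$, and let $r_\theta$ be the rotation by $\theta$.

\begin{prop}\label{prop_ath}
For every compact translation surface $X$ there is $\eta>0$ such that, for almost every $\theta$, the set of $t>0$ for which $g_tr_\theta X$ has no saddle connection shorter than $\eta$ has lower density at least $1/2$.
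\end{prop}

Finitely many marked points may be counted among the singularities here, as one sees by passing to a double cover branched over all of them.

\begin{proof}[Proof of Proposition \ref{prop_typical}]
Part (a) is the unique ergodicity theorem of Masur and Veech \cite{Ma,Ve}. For (b), note that along \eqref{eq_line} the difference $T^sb-b'$ always coincides with one of countably many affine functions of $\alpha$. By \eqref{eq_slopes}, its slope is negative unless $s=1$ and $Tb=0$. Likewise, $\zeta_j-b_i$ has positive slope for $j\ge2$. So (b) fails for at most countably many $\alpha$.

For (c) we use the suspension from \cite{Ma}. Join $(0,0)$ to $(1,0)$ by two broken lines with sides $(\xi_j,\tau_j)$, ordered by $j$ in the upper line and by $\pi(j)$ in the lower one. Glue the sides with equal indices. Mark all vertices and all points $(b_i,0)$, and call the resulting translation surface $X(\xi)$. The first return map of its vertical flow to $[0,1)\times\{0\}$ is $T_\xi$, and the return times are bounded in terms of $d$.

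We have $X(\xi(\alpha))=h_\alpha X(\xi^0)$, where $h_\alpha=\left(\begin{smallmatrix}1&\alpha\\0&1\end{smallmatrix}\right)$. Write $h_\alpha=p\,r_\theta$ with $p$ lower triangular. Then $\alpha\mapsto\theta$ is a diffeomorphism onto its image, and $g_tpg_{-t}$ is bounded for $t\ge0$. Therefore, for almost every $\alpha$, there is $\eta>0$ such that every interval $[t_0,3t_0]$ with large $t_0$ contains a time $t$ at which all saddle connections of $g_tX(\xi(\alpha))$ have length at least $\eta$.

Let $I$ be an $n$-cell. Between the returns number $-n$ and $n+1$, the flow lines through the interior of $I$ fill an immersed open rectangle of width $|I|$ and height at most $Cn$, free of marked points. Among the intervals $T^sI$, $|s|\le n$, one has its left endpoint in $\cB$, and one has its right endpoint in $\cB\cup\{1\}$. So both vertical sides of the rectangle contain marked points. The segment joining them is a saddle connection, and hence
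$$
e^t|I|+Ce^{-t}n\ge\eta .
$$
Let $m$ be the largest even integer with $2m\le\eta e^t/(2C)$. Then $\ell_{2m}\ge\eta e^{-t}/2\ge c/m$. Choosing $t_0=\log n+C'$ with a large constant $C'$, we obtain $m\in[n,n^4]$ for large $n$.
\end{proof}

For typical $\xi$, property (c) and the monotonicity of $\ell_n$ imply
\begin{equation}\label{eq_ell}
\ell_n\ge n^{-5}\quad\text{for large }n.
\end{equation}
By (a), $T$ has no periodic points. If $y'$ is the left endpoint of the $n$-cell containing $y$, and $0<|s|\le n$, then $T^sy-y=T^sy'-y'$, where $y'$ and $T^sy'$ are distinct endpoints of $2n$-cells. Thus
\begin{equation}\label{eq_return}
|T^sy-y|\ge\ell_{2n},\qquad 0<|s|\le n,\quad y\in[0,1).
\end{equation}

\section{A large deviation estimate for piecewise analytic cocycles}\label{sec_ldt}

In this section, a typical $\xi$ is fixed, and constants may depend on $\xi$ and $\cB$. Choose $\rho_0\in(0,1)$ such that each piece of $f$ is holomorphic in the $2\rho_0$-neighborhood of its interval. For an $n$-cell $I$, the restriction of $M_n$ to $I$ extends holomorphically to the $2\rho_0$-neighborhood of $I$ in $\mathbb C$. We denote the extension by $M_n^I$. At real points outside $I$, it generally differs from $M_n$.

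\subsection{Upper bounds}
We need a version of the usual uniform upper bound (compare \cite[Theorem 3.1]{JK3}) that is stable under arbitrary small perturbations.

\begin{lemma}\label{lemma_upper}
For every $E$ and $\eta>0$, there are $\delta>0$ and $n_0$ with the following property. If $n\ge n_0$, $y\in[0,1)$, and $S_s\in\mathrm{SL}(2,\mathbb C)$ satisfy $\|S_s-S(T^sy)\|\le\delta$, then
$$
\frac1n\log\|S_{n-1}\cdots S_0\|\le L(E)+\eta .
$$
\end{lemma}

\begin{proof}
Fix $m$ with $L_m<L+\eta/3$. For small $\delta$, uniform continuity gives
$$
\frac1m\log\|S_{s+m-1}\cdots S_s\|\le u_m(T^sy)+\frac\eta3.
$$
Split the product into blocks of length $m$, and average over the $m$ possible positions of the first block. This yields the upper bound $\frac1n\sum_{s<n}u_m(T^sy)+\eta/3+O(m/n)$. It remains to use Proposition \ref{prop_typical}(a).
\end{proof}

For $K\ge1$, $0<\rho\le\rho_0$ and $\Lambda\ge\rho$, consider the conditions
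\begin{equation}\label{eq_U}
\begin{gathered}
\log\|S(y)\|\le K\Lambda\quad\text{for all }y;\\
\frac1n\log\|M_n^I(z)\|\le\Lambda\quad\text{for all $n\ge1/\rho$, all $n$-cells $I$, and }\dist(z,I)\le\rho .
\end{gathered}
\end{equation}
Suppose that $L(E_0)>0$. By Lemma \ref{lemma_upper}, for every $\Lambda>L(E_0)$ there is $\rho$ such that \eqref{eq_U} holds for all $E$ near $E_0$. The constant $K$ can be chosen independently of $\Lambda$.

\subsection{The main estimate}

\begin{theorem}\label{th_ldt}
For every $A,K\ge1$ and $\sigma\in(0,1)$, there exists $\ep=\ep(A,K,\sigma)\in(0,1)$ with the following property. Suppose that \eqref{eq_U} holds, that $n\ge n_1(A,\rho)$ is a good scale, and that $L_n\ge(1-\ep)\Lambda$. Then
$$
|\{y\colon u_n(y)<(1-\sigma)\Lambda\}|\le n^{-A}.
$$
\end{theorem}

\begin{proof}
Put $\kappa=\sigma/(A+2)$ and $\ep=c\kappa^2/(32K)$. Since $n$ is good, every $n$-cell $I$ can be divided into half-open intervals with lengths between $c/(2n)$ and $c/n$. Altogether there are at most $2n/c$ such intervals. Let $I'\subset I$ be one of them.

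We claim that there is $y_0\in I'$ with
\begin{equation}\label{eq_onepoint}
u_n(y_0)\ge(1-\kappa)\Lambda .
\end{equation}
Suppose not. Since $|u_n(Ty)-u_n(y)|\le2K\Lambda/n$, we have $u_n<(1-\kappa/2)\Lambda$ on $T^sI'$ for $0\le s\le\kappa n/(4K)$. These sets are disjoint by \eqref{eq_return}, and $u_n\le\Lambda$ everywhere. Therefore
$$
\Lambda-L_n\ge\frac{\kappa\Lambda}{2}\cdot\frac{\kappa n}{4K}\cdot\frac{c}{2n}=2\ep\Lambda ,
$$
which contradicts the assumption on $L_n$.

Now let $Z\subset I'$ be a compact set of positive measure on which $u_n<(1-\sigma)\Lambda$. Let $D$ be the disc of radius $\rho$ centered at $y_0$, let $G$ be its Green's function, and put
$$
U(z)=\frac1{|Z|}\int_ZG(z,t)\,dt .
$$
The function $U$ is continuous on $\overline D$, harmonic in $D\setminus Z$, and vanishes on $\partial D$. We have $G(y_0,t)=\log(\rho/|t-y_0|)$ and $G(z,t)\le\log(2\rho/|z-t|)$. The integral of the last expression over a real set of measure $|Z|$ is largest when the set is an interval centered at $z$. Hence
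$$
U(y_0)\ge\log(\rho n),\qquad U\le P:=\log\frac{4e\rho}{|Z|}.
$$
The function
$$
\frac1n\log\|M_n^I(z)\|+\frac{\sigma\Lambda}{P}\,U(z)
$$
is continuous on $\overline D$, subharmonic in $D\setminus Z$, and at most $\Lambda$ on $Z\cup\partial D$. By the maximum principle, it is at most $\Lambda$ at $y_0$. Together with \eqref{eq_onepoint}, this gives $\sigma\log(\rho n)\le\kappa P$, that is,
$$
|Z|\le4e\rho\,(\rho n)^{-A-2}.
$$
Summation over all $I'$ completes the proof.
\end{proof}

\begin{cor}\label{cor_ldt}
Let $L(E)>0$, $A\ge 1$ and $0<\sigma<L(E)$. For all sufficiently large good scales $n$,
$$
|\{y\colon u_n(y)<L(E)-\sigma\}|\le n^{-A}.
$$
\end{cor}

\begin{proof}
Take $\ep=\ep(A,K,\sigma/L(E))$ and $\Lambda=L(E)/(1-\ep)$, and recall that $L_n\ge L$.
\end{proof}

\subsection{The proof of Theorem \ref{th_le}}
We use the avalanche principle of Goldstein and Schlag \cite[Proposition 2.2]{GS}, and their induction on scales. The principle states the following. If $B_1,\dots,B_l\in\mathrm{SL}(2,\R)$ satisfy $\|B_j\|\ge\mu>l$ and $\|B_{j+1}\|\|B_j\|<\mu^{1/2}\|B_{j+1}B_j\|$ for all $j$, then
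\begin{equation}\label{eq_ap}
\Bigl|\log\|B_l\cdots B_1\|-\sum_{j=1}^{l-1}\log\|B_{j+1}B_j\|+\sum_{j=2}^{l-1}\log\|B_j\|\Bigr|\le\frac{Cl}{\mu}.
\end{equation}
For even $n$, let $\widehat L_n=2L_n-L_{n/2}$. By subadditivity, $\widehat L_n\le L_n$.

\begin{lemma}\label{lemma_stable}
Suppose that \eqref{eq_U} holds, and let $\ep=\ep(10,K,1/10)$. If $n\ge n_2(K,\rho)$ is a good scale and $\widehat L_n\ge(1-\ep/2)\Lambda$, then $|L-\widehat L_n|\le CK\Lambda/n$.
\end{lemma}

\begin{proof}
Assume first only that $\widehat L_n\ge(1-\ep)\Lambda$. Let $n^2\le N\le n^9$, $l=\lfloor2N/n\rfloor$, and $B_j=M_{n/2}(T^{(j-1)n/2}y)$. By Theorem \ref{th_ldt}, outside a set of $y$ of measure $ln^{-10}\le2n^{-2}$, we have $\|B_{j+1}B_j\|\ge e^{0.9\Lambda n}$ for all $j<l$. Also $\|B_j\|\le e^{0.5\Lambda n}$. Thus \eqref{eq_ap} applies with $\mu=e^{0.4\Lambda n}$. On the exceptional set, the left hand side of \eqref{eq_ap} is $O(K\Lambda N)$. Integrating in $y$ and dividing by $N$, we obtain
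$$
|L_N-\widehat L_n|\le C_1K\Lambda/n .
$$
Proposition \ref{prop_typical}(c) provides a good scale $n'\in[2n^2,n^9]$. Taking $N=n'$ and $N=n'/2$, we get $|\widehat L_{n'}-\widehat L_n|\le3C_1K\Lambda/n$.

Now iterate this step. The errors add up to at most $6C_1K\Lambda/n\le\ep\Lambda/2$, so the assumption of the step is preserved. Along the resulting sequence of scales, $\widehat L_n$ converges to $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_le}]
The function $L$ is nonnegative and upper semicontinuous, so it is continuous at its zeros. Let $L(E_0)>0$, and take $\Lambda=(1+\ep/4)L(E_0)$. For each large good $n$, the hypotheses of Lemma \ref{lemma_stable} hold in a neighborhood of $E_0$, since $\widehat L_n$ is continuous and $\widehat L_n(E_0)\to L(E_0)$. Hence $\limsup_{E\to E_0}|L(E)-L(E_0)|\le2CK\Lambda/n$. Letting $n\to\infty$ proves continuity.

For the potential $\lambda f$ and $|E|\le|\lambda|\sup|f|+2$, conditions \eqref{eq_U} hold with $K=1$, $\rho=\rho_0$ and $\Lambda=\log(C|\lambda|)$. If $f$ is not constant on any interval, its distribution has no atoms. So, for every $\eta>0$,
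$$
\sup_E|\{y\colon|\lambda f(y)-E|<|\lambda|^{1-\eta}\}|\to0,\qquad|\lambda|\to\infty .
$$
If $y,\dots,T^{n-1}y$ avoid this set, then $\|M_n(y)\|\ge(|\lambda|^{1-\eta}-1)^n$. Therefore $L_n/\Lambda\to1$ for each fixed $n$, uniformly in $E$. It remains to apply Lemma \ref{lemma_stable} with an arbitrarily large fixed good scale.
\end{proof}

\section{Elimination of resonances and proof of Theorem \ref{main}}\label{sec_loc}

\subsection{Polynomially bounded solutions}
In this subsection, $\xi$ is typical, $L=L(E)>0$, and $0<\sigma\le L/10$. Let $\psi\ne0$ be a polynomially bounded solution of $H(x)\psi=E\psi$. We may assume that it is real. Put $\Psi(k)=(\psi(k),\psi(k-1))^{\top}$.

\begin{lemma}\label{lemma_regular}
If $n$ is even and large, and $u_n(T^{k-n/2}x)\ge L-\sigma$, then
\begin{equation}\label{eq_regular}
\|\Psi(k)\|\le e^{-(L-3\sigma)n/2}\bigl(\|\Psi(k+n/2)\|+\|\Psi(k-n/2)\|\bigr).
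\end{equation}
\end{lemma}

\begin{proof}
Write $M_n(T^{k-n/2}x)=M''M'$, where both factors have length $n/2$. Let $v=\Psi(k)/\|\Psi(k)\|$, and let $w\perp v$ be a unit vector. Since $\det M'=1$, we have $\|w^\top M'\|=\|(M')^{-1}v\|$. Inserting $vv^\top+ww^\top$ between the factors, we get
$$
\|M''M'\|\le\|M''v\|\,\|M'\|+\|M''\|\,\|(M')^{-1}v\|.
$$
By Lemma \ref{lemma_upper}, both $\|M'\|$ and $\|M''\|$ are at most $e^{(L+\sigma)n/2}$, and \eqref{eq_regular} follows.
\end{proof}

By Bernstein's approximation theorem, there is a function $f_n$, equal on each $[b_{i-1},b_i)$ to a real polynomial of degree at most $n^2$, with $\sup|f-f_n|\le Ce^{-c_0n^2}$. Let $H^{(n)}(x)$ and $M_n^{(n)}(y,E')$ be the operator and the $n$-step transfer matrix at the energy $E'$ built from $f_n$. Using the Hilbert--Schmidt norm, put
$$
Y_n(E',\Theta)=\{y\in[0,1)\colon\|M^{(n)}_n(y,E')\|_{\mathrm{HS}}^2<\Theta\}.
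$$
On each $n$-cell, this set is given by a polynomial inequality of degree at most $2n^3$. So it consists of at most $Cn^4$ intervals. Suppose that
\begin{equation}\label{eq_choice}
|E'-E|\le e^{-n^{3/2}},\qquad e^l\le\Theta\le e^{l+1},\qquad l=\lfloor2n(L-\sigma/2)\rfloor .
\end{equation}
Then, for large $n$, we have $\|M_n^{(n)}(y,E')-M_n(y)\|\le1$ for all $y$, and therefore
\begin{equation}\label{eq_sandwich}
\{u_n<L-\sigma\}\subset Y_n(E',\Theta)\subset\{u_n<L-\sigma/3\}.
\end{equation}

\begin{lemma}\label{lemma_energy}
For every large $n$, there are $j\le n^{40}$ and an eigenvalue $E'$ of $H^{(n)}_{[-j,j]}(x)$ such that $|E'-E|\le e^{-n^{3/2}}$.
\end{lemma}

\begin{proof}
Take a good scale $m\in[n^2,n^8]$. By \eqref{eq_sandwich} with $E'=E$ and Corollary \ref{cor_ldt}, the set $\{u_m<L-\sigma\}$ is covered by $Cm^4$ intervals of length at most $m^{-31}$. The points $T^sx$, $|s|\le m^6$, are distinct endpoints of $m^6$-cells, so they are $m^{-30}$-separated by \eqref{eq_ell}. Hence at most $Cm^4$ of them belong to this set.

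We can therefore choose $1\le j\le m^5$ such that Lemma \ref{lemma_regular} applies, with the length $m$, at both sites $k=\pm(j+1)$. As $\psi$ is polynomially bounded, $|\psi(\pm(j+1))|\le e^{-Lm/4}$. The restriction of $\psi$ to $[-j,j]$ has norm at least $\|\Psi(0)\|>0$, and $H_{[-j,j]}(x)-E$ maps it to a vector of norm at most $2e^{-Ln^2/4}$. Replacing $f$ by $f_n$ moves the eigenvalues by at most $Ce^{-c_0n^2}$.
\end{proof}

\subsection{An algebraic curve and its avoidance}
We now fix a segment \eqref{eq_line} and let $\alpha$ vary. The objects constructed in this subsection do not depend on $E$ or $\psi$.

\begin{lemma}\label{lemma_curve}
There is an integer $C_0$ with the following property. For every large $n$, there exist numbers $\Theta_l\in[e^l,e^{l+1}]$, $0\le l\le n^2$, and a nonzero real polynomial in $(\alpha,y)$ of degree at most $n^{C_0}$, whose zero set $\Gamma_n$ satisfies the following. For every $\alpha$, every $j\le n^{40}$, every eigenvalue $E'$ of $H^{(n)}_{[-j,j]}(x)$, and every $l\le n^2$, each endpoint $y$ of a component of $Y_n(E',\Theta_l)$ satisfies $(\alpha,y)\in\Gamma_n$.
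\end{lemma}

\begin{proof}
Let $R=n^{40}$. Consider the affine functions of $(\alpha,y)$
\begin{equation}\label{eq_lines}
y+\sum_{i=1}^dk_i(\zeta_i'-\zeta_i)-b,\qquad k_i\in\Z,\quad\sum_i|k_i|\le R,\quad b\in\cB\cup\{1\}.
\end{equation}
There are at most $CR^d$ of them, so they have at most $CR^{2d}$ sign patterns. The signs determine which exchanged interval, and which piece of $f$, contains each point $T^sy$ with $|s|\le R$. Hence, for each pattern, the values $f_n(T^sy)$, $|s|\le R$, are given by fixed polynomials in $(\alpha,y)$ of degree at most $n^2$.

Choose $j$, a pattern for $(\alpha,x)$, and a pattern for $(\alpha,y)$. They define polynomials
$$
P(\alpha,E')=\det\bigl(E'-H^{(n)}_{[-j,j]}(x)\bigr),\qquad Q(\alpha,y,E')=\|M_n^{(n)}(y,E')\|_{\mathrm{HS}}^2 ,
$$
and $P$ is monic in $E'$. The resultant
\begin{equation}\label{eq_res}
\prod_{E'\colon P(\alpha,E')=0}\bigl(Q(\alpha,y,E')-\Theta\bigr)
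\end{equation}
is a polynomial in $(\alpha,y)$ of degree at most $\deg P\cdot\deg Q$. It vanishes identically for only finitely many $\Theta$, as one sees by evaluating it at one point. Choose the numbers $\Theta_l$ outside all these finite sets.

Multiply together all functions \eqref{eq_lines} and all resultants \eqref{eq_res} with $\Theta=\Theta_l$. The degree of the product is bounded by a power of $n$. Let $y$ be an endpoint as in the statement. If none of the functions \eqref{eq_lines} vanishes at $(\alpha,y)$, then the pattern is constant near this point. In that case $Q(\alpha,y,E')=\Theta_l$ by continuity, and \eqref{eq_res} vanishes.
\end{proof}

Put
$$
N=N(n)=n^{2C_0+2},\qquad r=r(n)=N^{-31}.
$$

\begin{lemma}\label{lemma_sweep}
For almost every $\alpha$ and all large $n$,
\begin{equation}\label{eq_avoid}
\dist\bigl((\alpha,T^kx),\Gamma_n\bigr)>r\qquad\text{for }N\le|k|\le N^5.
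\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega_n$ be the set of $\alpha$ such that $\xi(\alpha)$ is typical, $\ell_{N^5}\ge N^{-25}$, and \eqref{eq_avoid} fails. By \eqref{eq_ell} and the Borel--Cantelli lemma, it suffices to show that $|\Omega_n|\le Cn^{-2}$.

Divide the $\alpha$-axis into intervals of length $r$, and let $W$ be one that contains a point $\alpha_0\in\Omega_n$. At $\alpha_0$, the points $T^kx$, $|k|\le N^5$, are distinct endpoints of $N^5$-cells. By Proposition \ref{prop_typical}(b), and since $x\ne0$, none of them is one of the $\zeta_j$. Thus they are at distance at least $N^{-25}$ from each other and from the endpoints of the exchanged intervals.

Let $x_k(\alpha)$ be the affine formula for $T^kx$ valid at $\alpha_0$. As $\alpha$ runs over $W$, the points $x_k(\alpha)$ and $\zeta_j$ move by at most $CN^5r=CN^{-26}$. Each $x_k(\alpha)$ therefore stays in the same exchanged interval, so that $T^kx=x_k(\alpha)$ throughout $W$. For the same reason, the intervals $x_k(W)$ are pairwise disjoint.

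Let $Z_W$ be the set of $y\in[0,1]$ such that $\dist((\alpha,y),\Gamma_n)\le r$ for some $\alpha\in W$. By \eqref{eq_steep} and disjointness,
$$
|\Omega_n\cap W|\le\sum_{N\le|k|\le N^5}\frac{|x_k(W)\cap Z_W|}{|k|}\le\frac{|Z_W|}{N}.
$$
The sets $W\times Z_W$ are disjoint and lie in the $2r$-neighborhood of $\Gamma_n$. Within a fixed bounded region, the $2r$-neighborhood of a real algebraic curve of degree $D$ has area at most $CD^2r$, see \cite{W}. Hence $\sum_W|Z_W|\le Cn^{2C_0}$, and $|\Omega_n|\le Cn^{-2}$.
\end{proof}

\subsection{The proof of Theorem \ref{main}}
Fix $\alpha$ such that $\xi(\alpha)$ is typical and the conclusion of Lemma \ref{lemma_sweep} holds. Let $E$, $\psi$ and $\sigma$ be as in the first subsection, and let $n$ be a large good scale. Take $E'$ from Lemma \ref{lemma_energy} and $l$ from \eqref{eq_choice}.

By \eqref{eq_sandwich} and Corollary \ref{cor_ldt} with $A=31(2C_0+2)$, the set $Y_n(E',\Theta_l)$ has measure at most $r$. Each of its points $y$ is thus within $r$ of an endpoint of its component, and Lemma \ref{lemma_curve} gives $\dist((\alpha,y),\Gamma_n)\le r$. In view of \eqref{eq_avoid} and \eqref{eq_sandwich}, we conclude that
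$$
u_n(T^kx)\ge L-\sigma\qquad\text{for }N(n)\le|k|\le N(n)^5 .
$$
The next good scale after $n$ is at most $(n+1)^4$. Hence the intervals $[2N(n),N(n)^5/2]$, with $n$ good, cover all large integers. It follows that there is $k_0$ such that, for every $|k|\ge k_0$, inequality \eqref{eq_regular} holds with some $n$ satisfying $2e^{-\sigma n/2}<1$.

Fix $k$, and let $\Phi(s)=\|\Psi(s)\|e^{-(L-4\sigma)|s-k|}$. Since $\psi$ is polynomially bounded, $\Phi$ attains its positive maximum at some $s_*$. If $|s_*|\ge k_0$, then \eqref{eq_regular} gives $\Phi(s_*)\le2e^{-\sigma n/2}\Phi(s_*)$, which is impossible. Therefore $|s_*|<k_0$, and
$$
\|\Psi(k)\|=\Phi(k)\le\Phi(s_*)\le Ce^{-(L-4\sigma)|k|},
$$
with $C$ independent of $k$. On the other hand, Lemma \ref{lemma_upper} gives $\|\Psi(k)\|\ge\|\Psi(0)\|e^{-(L+\sigma)|k|}$ for large $|k|$. As $\sigma$ is arbitrarily small, \eqref{eq_decay} follows.

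By Schnol's theorem, the spectral measures of $H(x)$ are carried by the energies that admit a nonzero polynomially bounded solution. This gives localization in $\{L>0\}$, and Fubini's theorem gives the statement for almost every $(\xi,x)$.\qed

\section{Arbitrary couplings and proof of Corollary \ref{cor_all}}

Fix a typical $\xi$. Let $\mu_y$ be the spectral measure of $H(y)$ at $\delta_0$, so that $\cN=\int_0^1\mu_y\,dy$. The next lemma extends to our setting the eigenvalue counting behind the Lipschitz bound on the integrated density of states in \cite{JK1}.

\begin{lemma}\label{lemma_flow}
The signed measure $\nu=\int_0^1f'(y)\mu_y\,dy$ has a bounded density.
\end{lemma}

\begin{proof}
Let $\varphi$ be a polynomial with $\varphi(0)=0$ and $\int_{|E|\le\sup|f|+2}|\varphi'(E)|\,dE=1$. It suffices to show that $\int\varphi'\,d\nu=O(1)$, uniformly in $\varphi$. Put $F_n(y)=\tr\varphi(H_{[0,n-1]}(y))$ and $F_0=0$. Removing a bond is a perturbation of rank two, so
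\begin{equation}\label{eq_additive}
F_{m+n}(y)=F_m(y)+F_n(T^my)+O(1),\qquad F_1=O(1).
\end{equation}
Write $[F](y)=F(y+0)-F(y-0)$, identifying $0$ with $1$. By Proposition \ref{prop_typical}(b), $F_n$ can jump only at $0$ and at the distinct points $T^{-s}b$, where $0\le s<n$ and $b\in\cB\setminus\{0\}$. Moreover, $T^s$ and $F_s$ are continuous at $T^{-s}b$. Thus $[F_n](T^{-s}b)=[F_{n-s}](b)+O(1)$, and
\begin{equation}\label{eq_jumps}
-\int_0^1F_n'(y)\,dy=[F_n](0)+\sum_{m=1}^n\ \sum_{b\in\cB\setminus\{0\}}[F_m](b)+O(n).
\end{equation}
The map $T$ translates the intervals cut out by $\cB$ onto those cut out by $T\cB$. By Proposition \ref{prop_typical}(b), $F_{m-1}$ is continuous at all points of $T\cB\setminus\{0\}$. Hence \eqref{eq_additive} gives
$$
\sum_{b\in\cB}[F_m](b)=\sum_{b\in\cB}[F_{m-1}](Tb)+O(1)=[F_{m-1}](0)+O(1).
$$
The sum in \eqref{eq_jumps} therefore telescopes, and $\int_0^1F_n'=O(n)$. On the other hand,
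$$
F_n'(y)=\sum_{s=0}^{n-1}f'(T^sy)\langle\delta_s,\varphi'(H_{[0,n-1]}(y))\delta_s\rangle .
$$
If $s$ is farther than $\deg\varphi$ from both ends, the integral of the $s$-th term equals $\int\varphi'\,d\nu$. Divide by $n$ and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_all}]
The set $Z=\{L=0\}$ is closed by Theorem \ref{th_le}. To see that $|Z|=0$, we argue as in \cite{DK,CDK}. Suppose that $|Z|>0$. By Kotani's theorem \cite{Ko}, any two sequences in the topological support of the distribution of the potential that agree for $n<0$ must then coincide.

For $b\in\cB\setminus\{0\}$, the two sequences $\lim_{y\to b\pm0}f(T^ny)$ lie in this support. They agree for $n<0$ by Proposition \ref{prop_typical}(b), so they agree for all $n$. Consequently, $f\circ T^n$ is continuous on $(0,1)$ for every $n\ge0$, and
$$
(f\circ T^n)(1-0)-(f\circ T^n)(0)=\int_0^1f'(T^ny)\,dy=\int_0^1f'(y)\,dy\ne0 .
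$$
Averaging over $n$ contradicts Proposition \ref{prop_typical}(a). Thus $|Z|=0$.

By Lemma \ref{lemma_flow}, $\nu(Z)=0$, while $\nu(\R)=\int_0^1f'\ne0$. So $\mu_y(\R\setminus Z)>0$ on a set of $y$ of positive measure. By ergodicity, the spectral projection of $H(x)$ onto $\R\setminus Z$ is nonzero for almost every $x$. If all pieces of $f$ are strictly increasing, then $f'>0$ almost everywhere, and $\nu(Z)=0$ forces $\mu_y(Z)=0$ for almost every $y$. Applying this to all $y=T^nx$, we see that the spectral projection onto $Z$ vanishes for almost every $x$. Both claims now follow from Theorem \ref{main}.
\end{proof}

\section{Potentials of bounded variation and proof of Theorem \ref{th_counter}}

In this section, $T$ is the rotation by an irrational $\alpha\in(0,1)$. Positivity of the Lyapunov exponent will come from the following variant of Herman's subharmonicity argument \cite{He}.

\begin{lemma}\label{lemma_energy_positive}
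Let $g$ be bounded and measurable, with
\begin{equation}\label{eq_finite_energy}
\mathcal I:=\int_0^1\!\!\int_0^1\log|g(x)-g(y)|\,dx\,dy>-\infty .
\end{equation}
For every $\eta>0$, there is $\lambda$ such that $\cN\{L>1\}>1-\eta$ for the potential $f=\lambda g$.
\end{lemma}

\begin{proof}
Let $E_i(x)$ be the eigenvalues of $H_{[0,n-1]}(x)$. The function
$$
D(\lambda)=\prod_{i,j}\bigl(E_i(x)-E_j(y)\bigr)=\det\bigl(H_{[0,n-1]}(x)\otimes1-1\otimes H_{[0,n-1]}(y)\bigr)
$$
is, for almost every $(x,y)$, a polynomial of degree $n^2$ with leading coefficient $\prod_{i,j}(g(T^ix)-g(T^jy))$. Let $m$ be the equilibrium measure of $[R,5R]$. This interval has capacity $R$, so $\int\log|\lambda-z|\,dm(\lambda)\ge\log R$ for all $z\in\mathbb C$. Hence
$$
\int\Bigl(\frac1{n^2}\int_0^1\!\!\int_0^1\log|D(\lambda)|\,dx\,dy\Bigr)dm(\lambda)\ge\log R+\mathcal I .
$$
The averaged eigenvalue distributions converge weakly to $\cN$, and the logarithm is upper semicontinuous. So the upper limit of the expression in parentheses is at most $\iint\log|E-E'|\,d\cN\,d\cN$, which equals $\int L\,d\cN$ by the Thouless formula. By Fatou's lemma, $\int L\,d\cN\ge\log R+\mathcal I-1$ for some $\lambda\in[R,5R]$. Since $L\le\log R+C$ on the spectrum, we obtain $\cN\{L\le1\}\le C/\log R$. Take $R$ large.
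\end{proof}

\begin{proof}[Proof of Theorem \ref{th_counter}]
We recall the standard tower structure of a rotation. Let $\theta_k=q_k\alpha-p_k$. For $k\ge1$, let $J_k$ be the half-open arc between $\theta_{k-1}$ and $\theta_k$ that contains $0$. We have $|J_k|\le2/q_k$. Cut each orbit into {\it $k$-blocks}, starting a new block at every visit to $J_k$. A block that starts between $0$ and $\theta_{k-1}$ is {\it long}, of length $q_k$. The others are {\it short}, of length $q_{k-1}$. A short $(k+1)$-block is a long $k$-block. A long $(k+1)$-block is a short $k$-block followed by $a_{k+1}$ long ones.

Let $\omega_0(x)$ be the position of $x$ in its $1$-block. For $k\ge1$, let $\omega_k(x)\in\{0,\dots,a_{k+1}\}$ be the number of the $k$-block containing $x$ within its $(k+1)$-block. Each $\omega_k$ is a step function with at most $2q_{k+1}$ jumps and with values in $[0,q_{k+1}]$. The digits $\omega_0(x),\dots,\omega_{k-1}(x)$ determine the position of $x$ in its $k$-block, and so confine $x$ to a set of measure at most $|J_k|$.

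Choose an infinite set $\mathcal K$ of positive integers, with gaps at least $8$, such that $a_{k+1}\ge4$ for $k\in\mathcal K$. Put $\widetilde\omega_k=\lceil\omega_k/4\rceil$ for $k\in\mathcal K$, and $\widetilde\omega_k=\omega_k$ otherwise. Define
$$
g=\sum_{k\ge0}\ep_k\widetilde\omega_k,\qquad\ep_k=\prod_{i=0}^k(2q_{i+1})^{-2}.
$$
The variation of $g$ is at most $\sum_k2q_{k+1}^2\ep_k<\infty$.

We check \eqref{eq_finite_energy}. If the digits $\widetilde\omega_i$ of $x$ and $y$ first differ at $i=k$, then $|g(x)-g(y)|\ge\ep_k/2$. The pairs $(x,y)$ whose digits $\widetilde\omega_i$ agree for all $i<k$ form a set of measure at most $4^{k/8+1}\cdot2/q_k\le Cq_k^{-1/2}$, because $q_k\ge2^{(k-1)/2}$. Since $\alpha$ is Diophantine, $\log(1/\ep_k)\le C(k+1)\log(2q_k)$. Hence $\sum_kq_k^{-1/2}\log(2/\ep_k)<\infty$, which proves \eqref{eq_finite_energy}. Let $f=\lambda g$, with $\lambda$ given by Lemma \ref{lemma_energy_positive}.

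For $k\in\mathcal K$, let $X_k$ be the set of $x$ such that $\omega_k(x)\equiv2\pmod 4$ and $\omega_k(x)+2\le a_{k+1}$. Such a point lies in the second of four consecutive long $k$-blocks, along which all $\widetilde\omega_i$ with $i\ge k$ are constant and all $\widetilde\omega_i$ with $i<k$ are $q_k$-periodic. Therefore
\begin{equation}\label{eq_gordon}
f(T^{s-q_k}x)=f(T^sx)=f(T^{s+q_k}x),\qquad0\le s<q_k .
\end{equation}
Moreover,
$$
|X_k|=\lfloor a_{k+1}/4\rfloor\,q_k|\theta_k|\ge\frac{\lfloor a_{k+1}/4\rfloor}{a_{k+1}+2}\ge\frac19 .
$$
So \eqref{eq_gordon} holds for infinitely many $k$ on a set of $x$ of measure at least $1/9$. By Gordon's lemma \cite{Go}, infinitely many such triple repetitions exclude eigenvalues of $H(x)$. Absence of eigenvalues is invariant under $T$, and hence holds for almost every $x$.
\end{proof}

\end{document}
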